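\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fcb}{Functional Correlation Bound}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{remark}[prop]{Remark}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\title{Functional Correlation Bounds and the Invariance Principle for Random Walks in Slowly-mixing Dynamic Environments}
\author{Claude}
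\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a nearest-neighbour random walk $X$ on $\Z$ driven by a stationary space-time random environment. Assume that functionals of two regions of size $R$, a time $g$ apart, have covariance $O((R/g)^a g^{-\gamma})$ for some $a$. For every $\gamma>1$ we prove that the walk has a speed $v$, that $X_n-vn$ is $O(n^{1/2})$ in $L^{2\gamma}$, and that the annealed invariance principle holds. We assume no uniform mixing, Markov property, regeneration structure or small parameter. Under covariance hypotheses of this kind, the known limit theorem was the law of large numbers of Blondel, Hil\'ario \& Teixeira, for $\gamma>8$.

The range $\gamma>1$ and the exponent $2\gamma$ are optimal, and the central limit theorem can fail if the hypothesis is imposed only for bounded $R/g$. The proof alternates two steps: (i) an induction on scales turns second moment bounds into higher moment bounds, (ii) monotonicity turns higher moment bounds into better second moment bounds.
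\end{abstract}

\section{Introduction}
Let $\omega=(\omega^-_{x,t},\omega^+_{x,t})$ be a bounded stationary random field on $\Z\times\R$. Consider a particle $X_t\in\Z$ which starts at the origin and jumps
\[
x\to x+1\ \text{ at rate }\omega^+_{x,t},\qquad x\to x-1\ \text{ at rate }\omega^-_{x,t}.
\]
This is a \emph{random walk in a dynamic random environment}. If $\omega$ forgets its past quickly, one expects the walk to have a deterministic speed $v$, and $n^{-1/2}(X_{nt}-vnt)$ to converge to a Brownian motion. The difficulty is that the walk selects the part of the environment that it sees, so it might spend most of its time in atypical regions.

This difficulty is absent when the environment mixes \emph{uniformly}, that is, whatever its past. Under hypotheses of that type there are general laws of large numbers \cite{AHR} and central limit theorems \cite{DKL,RV,BV}. Many natural environments do not mix uniformly. For these, central limit theorems have been proved by regeneration arguments adapted to the model, as for the contact process \cite{MV}, or for small perturbations of a well understood walk \cite{ABF}.

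Blondel, Hil\'ario and Teixeira \cite{BHT} showed that decay of covariances is enough for the law of large numbers. They assume that bounded functions of two boxes of side $5g$, a time $g$ apart, have covariance $O(g^{-\gamma})$ with $\gamma>8$. Fluctuations have been harder to treat. Lower bounds for symmetric, positively associated environments are given in \cite{BHKT}. A central limit theorem is proved in \cite{ABBT} for environments with an additional ``random Markov property'', which produces regeneration times. As far as we know, it has remained open whether decay of covariances alone implies the central limit theorem, even when the decay is exponential.

In this article we answer that question. If the covariance bound is allowed to deteriorate polynomially in the ratio of box size to gap, then the invariance principle holds in the optimal range $\gamma>1$. If the bound is assumed only for one fixed ratio, then no rate of decay is enough.

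Our method comes from Fleming-V\'azquez's proof of moment bounds for nonuniformly hyperbolic maps \cite{FV}. He cuts time into a large but fixed number of blocks, decouples nonlinear functionals of the blocks across gaps of macroscopic length, and closes an induction on the length of time. The long gaps are what make the exponents optimal. His argument takes a linear bound on the variance as input. For Birkhoff sums this follows by summing correlations, whereas for a random walk it is a main part of the problem. We therefore run the induction with an arbitrary growth exponent, and show that its conclusion improves that exponent. The improvement rests on a familiar property of coalescing walks: they stay ordered, and the mean distance between two of them is conserved.

\subsection{Illustrative examples}\label{sec:examples}
Our results give the invariance principle in the following environments. In each case the limiting variance is positive if the walk is elliptic.
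\begin{itemize}[leftmargin=*]
\item \textbf{Markov environments with a spectral gap.}\quad Let $\eta_t$ be a stationary, translation invariant Markov process on $\{0,1\}^\Z$ whose semigroup contracts mean zero functions exponentially in $L^2$. Let $\omega_{x,t}$ be a function of $\eta_t$ seen from $x$. The standard example is the East model \cite{AD}. The law of large numbers is in \cite{BHT}, and the invariance principle of \cite{ABF} requires a perturbation which is small compared with the gap. We need no smallness.

\item \textbf{Functions of independent noise.}\quad Let $\mathcal N_I$ be the $\sigma$-algebra generated during the time interval $I$ by a noise which is independent over disjoint intervals. Suppose that
\[
\E\bigl|\omega_{x,t}-\E[\omega_{x,t}\mid\mathcal N_{(t-r,t+r)}]\bigr|\le Cr^{-\beta},\qquad\beta>3 .
\]
For local functions of the supercritical contact process in its upper invariant measure, the left-hand side decays exponentially \cite[Theorem~I.2.30]{Li}.

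\item \textbf{Gaussian fields.}\quad Let $\omega_{x,t}=\phi(Z_{x,t})$, where $\phi$ is Lipschitz and $Z$ is a stationary Gaussian field with $|\Cov(Z_{x,t},Z_{x',t'})|\le C|t-t'|^{-\beta}$, $\beta>5$. The field may be analytic in time, in which case its past determines its future.
\end{itemize}

\textbf{Notation}\quad We write $|\cdot|_p$ for the $L^p$ norm, and $\Cov(U,V)=\E[UV]-\E U\,\E V$, also for complex variables. Diameters are taken in the maximum norm, and values of $\omega$ are compared in the $\ell^1$ norm. The constant $C$ may change between occurrences.

Section~\ref{sec:results} contains the definitions and theorems, and Section~\ref{sec:env} checks the hypotheses for the examples. Section~\ref{sec:weak} transfers weak dependence from the environment to the walk. Moment bounds are proved in Section~\ref{sec:moments} and the invariance principle in Section~\ref{sec:wip}. Section~\ref{sec:optimal} gives the counterexamples.

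\section{Main results}\label{sec:results}
We treat discrete and continuous time together. Fix $\rho\in[0,1]$. An \emph{environment} is a jointly measurable random field
\[
\omega_{x,t}=(\omega^-_{x,t},\omega^+_{x,t})\in[0,\rho]\times[0,1-\rho],\qquad(x,t)\in\Z\times\R,
\]
whose law is invariant under shifts by $\Z^2$. The \emph{clock} $\cT$ is either $\Z$ or a unit rate Poisson process independent of $\omega$. Each $t\in\cT$ carries an independent uniform variable $u_t\in[0,1]$. At time $t\in\cT$, a walker at $x$ steps left if $u_t<\omega^-_{x,t}$, steps right if $u_t>1-\omega^+_{x,t}$, and otherwise stays. Let $X$ be the walk with $X_0=0$. The measure $\PP$ is \emph{annealed}: it averages over $\omega$, $\cT$ and $u$.

With $\rho=\frac12$ and a Poisson clock, this covers all bounded jump rates after rescaling time. With $\rho=0$ and $\cT=\Z$, it covers discrete time walks with steps $\pm1$ after the change of variable $x\mapsto(x+t)/2$.

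For finite sets $B,B'\subset\Z\times\R$, let
\[
\dep(B,B')=\sup\bigl|\Cov\bigl(G(\omega|_B),G'(\omega|_{B'})\bigr)\bigr|,
\]
where $G,G'$ are real functions, bounded by $1$ and $1$-Lipschitz in each argument separately. The next definition is a space-time analogue of conditions in \cite{Le,FV}.

\begin{defn}
The environment satisfies the \fcb{} with rate $g^{-\gamma}$ if there are $C,a\ge0$ such that, for all $R\ge g\ge1$,
\begin{equation}\label{eq:fcb}
\dep(B,B')\le C(R/g)^a g^{-\gamma}
\end{equation}
whenever each of $B,B'$ has diameter at most $R$ and at most $R^2$ points, and all times in $B'$ exceed all times in $B$ by at least $g$.
\end{defn}

In particular, it suffices that \eqref{eq:fcb} holds for bounded measurable functions of two boxes of side $R$. From now on the walk is observed at integer times. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\gamma>1$ and suppose that the environment satisfies the \fcb{} with rate $g^{-\gamma}$. Then there are $v\in\R$, $\sigma\ge0$ and $C,c>0$ such that:
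\begin{enumerate}[label=(\alph*)]
\item $\bigl|\max_{t\le n}|X_t-vt|\bigr|_{2\gamma}\le Cn^{1/2}$ for all $n\ge1$. In particular, $X_n/n\to v$ almost surely.
\item $|\E X_n-vn|\le Cn^{1/2-c}$ and $|\Var X_n-\sigma^2n|\le Cn^{1-c}$ for all $n\ge1$.
\item The processes $n^{-1/2}(X_{\lfloor nt\rfloor}-vnt)$ converge weakly in $D[0,1]$ to Brownian motion with variance $\sigma^2$.
\end{enumerate}
\end{theorem}

This theorem allows a walk which never moves, so positivity of $\sigma$ needs further assumptions. We call the environment \emph{elliptic} if $\omega^+\ge\varepsilon$ and $\omega^-+\omega^+\le1-\varepsilon$ for some constant $\varepsilon>0$.

\begin{defn}
The environment satisfies the Cone Bound if for each $\Lambda\ge1$ there is $C$ such that $\dep(B,B')\le C/g$ for all $g\ge1$ and all finite $B\subset\{t\le-g\}$, $B'\subset\{t\ge g\}$ with the following properties: $|x|\le\Lambda|t|$ on $B\cup B'$, and for every $R$ at most $\Lambda R^2$ points of $B\cup B'$ have $|t|\le R$.
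\end{defn}

This is again a bound on covariances, and involves no uniformity in the past.

\begin{theorem}\label{thm:positive}
In Theorem~\ref{thm:main}, suppose also that the environment is elliptic and satisfies the Cone Bound. Then $\sigma>0$.
\end{theorem}

Our last result shows that Theorem~\ref{thm:main} is sharp in three respects.

\begin{theorem}\label{thm:optimal}
Let $\cT=\Z$ and $Y_n=n^{-1/2}(X_n-\E X_n)$. Given $\gamma>1$ and $A\ge1$, each of the following occurs for some elliptic environment.
\begin{enumerate}[label=(\alph*)]
\item The \fcb{} holds with rate $g^{-1}$, and $(Y_n)$ is not tight.
\item The \fcb{} holds with rate $g^{-\gamma}$, and $|Y_n|_q\to\infty$ for all $q>2\gamma$.
\item For all $g\ge2$, the restrictions of $\omega$ to two time windows of length at most $Ag$, at distance at least $g$, are independent. However, $(Y_n)$ has a non-Gaussian subsequential limit.
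\end{enumerate}
\end{theorem}

\begin{remark}
Our hypotheses allow $\omega$ to be constant in space and i.i.d.\ in time, so they cannot imply a quenched invariance principle with deterministic centring. The proofs use the order of $\Z$ and do not apply in higher dimensions. We make no claim about conservative environments such as the exclusion process.
\end{remark}

\section{Environments satisfying the correlation bounds}\label{sec:env}
\begin{prop}
The environments of Section~\ref{sec:examples} satisfy the Cone Bound, and the \fcb{} for some $\gamma>1$.
\end{prop}
\begin{proof}
With a spectral gap, the Markov property gives $\dep(B,B')\le Ce^{-\lambda g}$ for some $\lambda>0$, whatever the size of $B$ and $B'$.

For the other examples, let $t_0$ be the time midway between $B$ and $B'$ in the setting of \eqref{eq:fcb}, and let $t_0=0$ in that of the Cone Bound. For $b>2$ put $\Sigma_b=\sum_{(x,t)\in B\cup B'}|t-t_0|^{-b}$. In the first setting $\Sigma_b\le C(R/g)^2g^{2-b}$. In the second, summing over dyadic ranges of $|t|$ gives $\Sigma_b\le Cg^{2-b}$.

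For functions of independent noise, replace each $\omega_{x,t}$ by its conditional expectation with $r=|t-t_0|$. The two functionals become independent, so $\dep(B,B')\le C\Sigma_\beta$. This gives both bounds, with $\gamma=\beta-2$.

For Gaussian fields, the Gaussian interpolation formula for covariances gives
\[
\dep(B,B')\le\Lip(\phi)^2\sum_{z\in B,\,z'\in B'}|\Cov(Z_z,Z_{z'})|\le C\Sigma_{\beta/2}^2,
\]
because $|t-t'|^2\ge|t-t_0||t'-t_0|$. This gives both bounds, with $\gamma=\beta-4$.
\end{proof}

\section{Weak dependence for monotone flows}\label{sec:weak}
In Sections~\ref{sec:weak}--\ref{sec:wip} we assume \eqref{eq:fcb} with $\gamma>1$.

For integers $s\le t$, let $\Phi_{s,t}(x)$ be the position at time $t$ of the walker started from $x$ at time $s$. All walkers use the same clock and the same uniform variables, so $X_t=\Phi_{s,t}(X_s)$. The law of $\Phi$ is invariant under space-time shifts by $\Z^2$. At a given ring of the clock, all walkers which move take one step in the same direction. Hence
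\begin{equation}\label{eq:monotone}
x\le y\quad\Longrightarrow\quad\Phi_{s,t}(x)\le\Phi_{s,t}(y).
\end{equation}
A monotone coupling is also the basis of \cite{BHT}. Let $T_{s,t}=\#(\cT\cap(s,t])$. Since $\E e^{2T_{0,n}}\le e^{7n}$, we have
\begin{equation}\label{eq:speed}
|\Phi_{s,t}(x)-x|\le T_{s,t},\qquad\PP(T_{s,t}>y)\le e^{-y}\quad\text{for }y\ge7(t-s).
\end{equation}
For a finite set $Y\subset\Z$ and a time interval $I$, let $\mathcal F(Y,I)$ be generated by the variables $\Phi_{s,t}(y)$ with $y\in Y$ and $s\le t$ in $I$.

\begin{lemma}\label{lem:flow}
Let $R\ge g\ge1$. Suppose that $Y,Y',I,I'$ have diameter at most $R$, and that $I'$ begins at least $g$ after $I$ ends. If $U,V$ are complex variables bounded by $1$, measurable with respect to $\mathcal F(Y,I)$ and $\mathcal F(Y',I')$ respectively, then $|\Cov(U,V)|\le C(R/g)^ag^{-\gamma}$.
\end{lemma}
\begin{proof}
We may take $U,V$ real. The variables $\E[U\mid\cT]$ and $\E[V\mid\cT]$ depend on the clock in disjoint intervals, so they are independent. It therefore suffices to bound the mean of the conditional covariance given $\cT$. By \eqref{eq:speed}, at a cost of $Ce^{-7R}\le Cg^{-\gamma}$ we may fix a clock with at most $7R$ rings in each interval.

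Let $\bar U(\omega),\bar V(\omega)$ be the averages of $U,V$ over the uniform variables. These involve disjoint sets of uniform variables, so the conditional covariance is $\Cov(\bar U,\bar V)$. Now $\bar U$ depends only on the $\omega_{x,t}$ with $t\in\cT\cap I$ and $x$ within $7R$ of $Y$. This set has diameter at most $15R$ and at most $(15R)^2$ points. Changing $\omega_{x,t}$ to $\omega'_{x,t}$ alters the move prescribed at $(x,t)$ with probability at most $|\omega_{x,t}-\omega'_{x,t}|$. So $\bar U$ is $2$-Lipschitz in each argument. The same holds for $\bar V$, and \eqref{eq:fcb} applies.
\end{proof}

Lemma~\ref{lem:flow} concerns walkers started from deterministic points. An increment of $X$ starts from a random point, which is correlated with the environment ahead of it. The next lemma shows that it is enough to predict this point roughly.

\begin{lemma}\label{lem:sandwich}
Let $n,m\ge0$ and $\ell\ge1$ be integers. Let $(A_j)_{j\in\cJ}$ be finitely many disjoint events, let $y_j\in\Z$, and put
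\[
G=\bigcup_{j\in\cJ}\bigl(A_j\cap\{y_j\le X_n\le y_j+\ell\}\bigr).
\]
Let $|U|\le1$. Suppose that $|\Cov(\one_{A_j},V)|\le\delta$ and $|\Cov(U\one_{A_j},V)|\le\delta$ whenever $V$ is a function of $\Phi_{n,n+m}(y_j)$ and $\Phi_{n,n+m}(y_j+\ell)$ with $|V|\le1$. Then for every $f\colon\Z\to\C$ with $|f|\le1$,
\[
\bigl|\E[Uf(X_{n+m}-X_n)]-\E U\,\E f(X_m)\bigr|\le3\PP(G^c)+2\ell\Lip(f)+3\delta\,\#\cJ .
\]
\end{lemma}
\begin{proof}
Put
\[
Y_j=\Phi_{n,n+m}(y_j)-y_j,\qquad\Delta_j=\Phi_{n,n+m}(y_j+\ell)-\Phi_{n,n+m}(y_j).
\]
By stationarity $Y_j$ has the law of $X_m$ and $\E\Delta_j=\ell$. By \eqref{eq:monotone}, $\Delta_j\ge0$, and on $A_j\cap G$ we have $-\ell\le X_{n+m}-X_n-Y_j\le\Delta_j$. Thus, with $V_j=\min\{2,\Lip(f)\Delta_j\}$,
\[
\Bigl|Uf(X_{n+m}-X_n)-\sum_jU\one_{A_j}f(Y_j)\Bigr|\le2\cdot\one_{G^c}+\ell\Lip(f)+\sum_j\one_{A_j}V_j .
\]
Since $\E V_j\le\ell\Lip(f)$, the last sum has mean at most $\ell\Lip(f)+2\delta\,\#\cJ$. Finally, $\sum_j\E[U\one_{A_j}f(Y_j)]$ differs from $\E U\,\E f(X_m)$ by at most $\delta\,\#\cJ+\PP(G^c)$.
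\end{proof}

\section{Moment bounds}\label{sec:moments}
Given $v\in\R$, write $\bar X_t=X_t-vt$ and $M_n=\max_{0\le t\le n}|\bar X_t|$. For $h\in[\frac12,1]$ we consider the statement
\begin{equation}\tag{$H_h$}
\text{there are $v$ and $D$ such that }|M_n|_{2\gamma}\le Dn^h\text{ for all }n\ge1 .
\end{equation}
By \eqref{eq:speed}, $(H_1)$ holds with $v=0$. We shall lower $h$ to $\frac12$ in finitely many steps.

\subsection{From second moments to higher moments}
Fix $v$, integers $k,K,x\ge1$, and $n\ge2k$. Put $t_i=\lfloor in/k\rfloor$ and $m=\lceil n/k\rceil$, so that
\[
n/(2k)\le t_{i+1}-t_i\le m\le2n/k .
\]
Let $z_{i,l}=\lfloor vt_i\rfloor+lx$. For $t\ge t_i$ define
\[
Z_i(t)=\max_{|l|\le K+1}\bigl|\Phi_{t_i,t}(z_{i,l})-z_{i,l}-v(t-t_i)\bigr| .
\]
Let $\mathcal B$ be the event that $Z_i(t)>x$ for some $i<k$ and some $t\in[t_i,t_{i+1}]$.

\begin{prop}\label{prop:grid}
If $|\bar X_{t_i}|\le Kx$, then $|\bar X_t-\bar X_{t_i}|\le x+Z_i(t)$ for all $t\ge t_i$. Moreover, $\PP(\mathcal B)\le(2K+3)k\,\PP(M_m>x)$.
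\end{prop}
\begin{proof}
The point $X_{t_i}$ lies between two consecutive points $z_{i,l}$ with $|l|\le K+1$. By \eqref{eq:monotone}, the walk stays between the two walkers started there. This gives the first assertion. The second follows from stationarity and a union bound.
\end{proof}

The following lemma is our version of the induction in \cite[Section~5]{FV}. The decomposition of a large excursion is modelled on Hoffmann-J{\o}rgensen's inequality \cite{HJ}.

\begin{lemma}\label{lem:upgrade}
Let $h\in[\frac12,1]$. If $|X_n-vn|_2\le Cn^h$ for some $v$ and all $n\ge1$, then $(H_h)$ holds with this $v$.
\end{lemma}
\begin{proof}
Write $p=2\gamma$.

\textbf{\underline{Claim.}} There is $C_0$, and for each $k\ge1$ there is $C_k$, such that for all $n\ge2k$,
\begin{equation}\label{eq:claim}
\E M_n^p\le C_0k\,\E M_m^p+C_kn^{ph}.
\end{equation}

Assume the claim. Since $ph\ge\gamma>1$, we can fix $k\ge3$ with $C_0k(2/k)^{ph}\le\frac12$. Choose $D$ such that $D^p\ge2C_k$ and $\E M_n^p\le D^pn^{ph}$ for $n<2k$. As $m\le2n/k<n$, the claim extends this inequality to all $n$ by induction.

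To prove the claim, let $J=\lfloor\gamma\rfloor+1$ and $K=10J$. Let $x$ be an integer with $1\le x\le(7+|v|)n$. For $i<i'\le k$ put $E_{i,i'}=\{Z_i(t_{i'})>x\}$. By Chebyshev's inequality, $\PP(E_{i,i'})\le C(n^h/x)^2$.

Suppose that $M_n>Kx$ and that $\mathcal B$ does not occur. Let $\tau$ be the first time with $|\bar X_\tau|>Kx$, and define $i^*$ by $t_{i^*}<\tau\le t_{i^*+1}$. By Proposition~\ref{prop:grid}, the sequence $r_i=|\bar X_{t_i}|$, $0\le i\le i^*$, starts at $0$, changes by at most $2x$ at each step, and ends above $(K-2)x$.

For $0\le q<2J$, let $i_q$ be the first index with $r_{i_q}\ge5qx$. Then $r_{i_q}<(5q+2)x$. So the indices $i_q$ increase strictly and $r_{i_{q+1}}-r_{i_q}>3x$. By Proposition~\ref{prop:grid} again, the $J$ events
\[
E_{i_0,i_1},\quad E_{i_2,i_3},\quad\dots,\quad E_{i_{2J-2},i_{2J-1}}
\]
all occur.

For a fixed choice of indices, these events concern time intervals separated by gaps of at least $n/(2k)$. They involve only walkers started within $Cn$ of the origin. Split them off one at a time, last first, using Lemma~\ref{lem:flow} with $R=Cn$ and $g=n/(2k)$. Their intersection has probability at most $C(n^h/x)^{2J}+C_kn^{-\gamma}$. There are at most $(k+1)^{2J}$ choices of indices, so
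\begin{equation}\label{eq:tail}
\PP(M_n>Kx)\le(2K+3)k\,\PP(M_m>x)+C_k(n^h/x)^{2J}+C_kn^{-\gamma}.
\end{equation}

Now $\E M_n^p\le C+C\sum_{x\ge1}x^{p-1}\PP(M_n>Kx)$, with $C$ independent of $k$. The terms with $x\le n^h$ contribute $O(n^{ph})$. Those with $x>(7+|v|)n$ contribute $O(1)$, by \eqref{eq:speed}. For the remaining terms we use \eqref{eq:tail}. Its three parts contribute at most $Ck\,\E M_m^p$, $C_kn^{ph}$ and $C_kn^{p-\gamma}$ respectively, where the second bound uses $2J>p$. Since $p-\gamma=p/2\le ph$, this proves \eqref{eq:claim}.
\end{proof}

\subsection{A correlation bound for the walk}
Define the positive constants
\[
\kappa=\frac1{8(a+\gamma+1)},\qquad c=\frac\kappa2\Bigl(1-\frac1\gamma\Bigr).
\]
It is important that they do not depend on $h$.

\begin{lemma}\label{lem:walk}
Assume $(H_h)$. Let $N\ge1$, let $n,m\ge0$ with $n+m\le N$, and let $\lambda\ge1$. Suppose that $F\colon\R^{n+1}\to\C$ and $f\colon\R\to\C$ are bounded by $1$ and are $\lambda N^{-h}$-Lipschitz for the maximum norm. Then, writing $F$ for $F(\bar X_0,\dots,\bar X_n)$,
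\[
\bigl|\E[F\,f(\bar X_{n+m}-\bar X_n)]-\E F\,\E f(\bar X_m)\bigr|\le C\lambda N^{-\kappa}.
\]
\end{lemma}
\begin{proof}
Put
\[
g=\lceil N^{1-8\kappa}\rceil,\qquad w=\lceil N^{h-2\kappa}\rceil,\qquad L=N^{h+\kappa},\qquad s=\max\{n-g,0\}.
\]
Let $\cJ$ be the set of $j\in\Z$ such that $[jw,(j+1)w)$ meets $[vs-L,vs+L]$. Then $\#\cJ\le4N^{3\kappa}$. Let $A_j=\{jw\le X_s<(j+1)w\}$.

Let $G_0$ be the event that $|\bar X_s|\le L$, and that for all $j\in\cJ$ and $y\in\{jw,(j+1)w\}$,
\[
|\Phi_{s,t}(y)-y-v(t-s)|\le w\qquad\text{for }s\le t\le n .
\]
By Chebyshev's inequality and $h\ge\frac12$,
\[
\PP(G_0^c)\le D^2N^{-2\kappa}+8N^{3\kappa}D^2g^{2h}w^{-2}\le C\bigl(N^{-2\kappa}+N^{7\kappa-16\kappa h}\bigr)\le CN^{-\kappa}.
\]
On $A_j\cap G_0$, monotonicity gives
\[
(j-1)w\le X_t-v(t-s)\le(j+2)w\qquad\text{for }s\le t\le n .
\]
This has two consequences. First, $y_j\le X_n\le y_j+3w$, where $y_j=\lfloor(j-1)w+v(n-s)\rfloor$. Second, $|\bar X_t-\bar X_s|\le2w$ for $s\le t\le n$. Hence $U=F(\bar X_0,\dots,\bar X_s,\bar X_s,\dots,\bar X_s)$ satisfies $\E|F-U|\le C\lambda N^{-\kappa}$.

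We apply Lemma~\ref{lem:sandwich} with $\ell=3w$ to the function $f(\cdot-vm)$. Its event $G$ contains $G_0$. If $s=0$, then $U$ and $A_j$ are deterministic and we can take $\delta=0$. Otherwise Lemma~\ref{lem:flow}, with $R=6N$, allows
\[
\delta=CN^{8\kappa(a+\gamma)-\gamma}=CN^{1-8\kappa-\gamma}\le CN^{-8\kappa}.
\]
The error in Lemma~\ref{lem:sandwich} is therefore at most $C(N^{-\kappa}+\lambda N^{-2\kappa}+N^{-5\kappa})$.
\end{proof}

\begin{lemma}\label{lem:additive}
Assume $(H_h)$. Then for $n,m\ge1$ and $N=n+m$,
\[
|\E X_N-\E X_n-\E X_m|\le CN^{h-2c},\qquad|\Var X_N-\Var X_n-\Var X_m|\le CN^{2h-2c}.
\]
\end{lemma}
\begin{proof}
The variables $\xi=N^{-h}\bar X_n$, $\eta=N^{-h}(\bar X_N-\bar X_n)$ and $\eta'=N^{-h}\bar X_m$ have $L^{2\gamma}$ norm at most $2D$. For $K\ge1$ let $\chi(y)=\max\{-K,\min\{y,K\}\}$. Let $(i,j)$ be one of $(0,1)$, $(1,1)$, $(0,2)$. Applying Lemma~\ref{lem:walk} to powers of $\chi/K$ gives
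\[
\bigl|\E[\chi(\xi)^i\chi(\eta)^j]-\E[\chi(\xi)^i]\,\E[\chi(\eta')^j]\bigr|\le CK^2N^{-\kappa}.
\]
Removing $\chi$ changes the two terms by at most $CK^{2-2\gamma}$. With $K=N^{\kappa/(2\gamma)}$, both errors are $O(N^{-2c})$. So $\E\eta-\E\eta'$, $\Cov(\xi,\eta)$ and $\Var\eta-\Var\eta'$ are all $O(N^{-2c})$, which is what we need.
\end{proof}

We combine this with a standard fact about almost additive sequences.

\begin{prop}\label{prop:almost}
Let $e>0$, $e\ne1$. If $|b_{n+m}-b_n-b_m|\le C(n+m)^e$ for all $n,m\ge1$, then $b_n=bn+O(n^e)$ for some $b\in\R$.
\end{prop}
\begin{proof}
If $e<1$, telescoping shows that $B(n)=\lim_j2^{-j}b_{2^jn}$ exists and equals $b_n+O(n^e)$. The function $B$ is additive, hence linear. If $e>1$, use $\lfloor n/2\rfloor^e+\lceil n/2\rceil^e\le(2/3)^{e-1}n^e$ for $n\ge2$ to obtain $b_n=O(n^e)$ by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a) and (b)]
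Assume $(H_h)$ and put $h'=\max\{\frac12,h-\frac c2\}$. By Lemma~\ref{lem:additive} and Proposition~\ref{prop:almost}, $\E X_n=v'n+O(n^{h-2c})$ for some $v'$. If $2h-2c<1$, the same results give $\Var X_n=O(n)$. Otherwise we use them with $e=2h-c>1$, and get $\Var X_n=O(n^{2h-c})$. In both cases $|X_n-v'n|_2\le Cn^{h'}$, so Lemma~\ref{lem:upgrade} gives $(H_{h'})$.

Starting from $(H_1)$, we reach $(H_{1/2})$ after finitely many steps. This is the moment bound in (a). Almost sure convergence follows from the Borel--Cantelli lemma applied to $M_{2^j}$.

One more application, with $h=\frac12$, gives $\E X_n=v'n+O(n^{1/2-2c})$ and
\begin{equation}\label{eq:variance}
\Var X_n=\sigma^2n+O(n^{1-2c})
\end{equation}
for some $\sigma\ge0$. By (a) we have $v'=v$. This proves (b).
\end{proof}

\section{The invariance principle}\label{sec:wip}
\subsection{Convergence to Brownian motion}
\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
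Let $W_n(t)=n^{-1/2}\bar X_{\lfloor nt\rfloor}$. Fix $\epsilon>0$ and apply Proposition~\ref{prop:grid} with $x=\lceil\epsilon\sqrt n\rceil$. By part (a),
\[
\PP\Bigl(\max_{i<k}\max_{t_i\le t\le t_{i+1}}|\bar X_t-\bar X_{t_i}|>2x\Bigr)\le\PP(M_n>Kx)+\PP(\mathcal B)\le\frac{C}{K^2\epsilon^2}+\frac{CKk^{1-\gamma}}{\epsilon^{2\gamma}} .
\]
The right-hand side can be made arbitrarily small by choosing first $K$ and then $k$. So $(W_n)$ is tight, and every subsequential limit $W$ is continuous.

Let $0\le s_1\le\dots\le s_j\le s\le s+t\le1$ and $\theta,\theta_1,\dots,\theta_j\in\R$. Apply Lemma~\ref{lem:walk} with $h=\frac12$ to complex exponentials, and pass to the limit along the subsequence. This gives
\[
\E\bigl[e^{i\sum_l\theta_lW(s_l)}\,e^{i\theta(W(s+t)-W(s))}\bigr]=\E\bigl[e^{i\sum_l\theta_lW(s_l)}\bigr]\,\E\bigl[e^{i\theta W(t)}\bigr].
\]
Thus $W$ is continuous with stationary independent increments, so it is a Brownian motion with drift. By (a), $W_n(1)^2$ is uniformly integrable. Hence (b) shows that the drift is zero and the variance is $\sigma^2$.
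\end{proof}

\subsection{Positivity of the variance}
In this subsection we assume ellipticity and the Cone Bound. By \eqref{eq:variance}, it suffices to rule out $\Var X_n=O(n^{1-2c})$.

Let $\varphi_n(\theta)=\E e^{i\theta X_n}$ and $\psi_n=1-|\varphi_n|^2$. We measure the spread of $X_n$ by
\[
S_n=\sup_{\theta>0}\theta^{-1/4}\psi_n(\theta).
\]
If $X_n'$ is an independent copy of $X_n$, then $\psi_n(\theta)=\E[1-\cos\theta(X_n-X_n')]$. It follows that
\begin{equation}\label{eq:spread}
S_n\le C(\Var X_n)^{1/8},\qquad\psi_n(r\theta)\le r^2\psi_n(\theta)\quad\text{for integers }r\ge1 .
\end{equation}
The truncation inequality $\PP(|X_n-X_n'|>L)\le L\int_0^{2/L}\psi_n$ shows that for each $L>0$ there is $y$ with
\begin{equation}\label{eq:trunc}
\PP(|X_n-y|>L)\le CS_nL^{-1/4}.
\end{equation}

\begin{lemma}\label{lem:unbounded}
The sequence $S_n$ is unbounded.
\end{lemma}
\begin{proof}
If not, then by \eqref{eq:trunc} there are an integer $L$ and points $y_n$ with $\PP(|X_n-y_n|\le L)\ge0.9$ for all $n$. Let $\tilde X$ start at $2L+1$, with the same environment and clock as $X$ but with independent uniform variables. Put $d=4L+1$. By stationarity, $\PP(0<\tilde X_n-X_n\le d)\ge0.8$.

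Let $\tau$ be the first time in $\cT$ at which the walks meet. Exchanging them after $\tau$ preserves their joint law, so $\PP(\tau\le n,\ \tilde X_n>X_n)\le\frac12$. Hence
\[
\PP(\tau>n,\ 0<\tilde X_n-X_n\le d)\ge0.3 .
\]
On this event, the walks meet if $X$ steps right and $\tilde X$ stays at each of the next $\tilde X_n-X_n$ rings. By ellipticity, $\PP(n<\tau\le n+d)\ge0.3\,\varepsilon^{2d}\,\PP(T_{0,d}\ge d)>0$ for every $n$. This is impossible, because these probabilities are summable.
\end{proof}

\begin{lemma}\label{lem:char}
For all integers $n,m,g\ge1$ and all $\theta>0$, $L\ge g$, $y\in\R$,
\[
|\varphi_{n+m}(\theta)-\varphi_n(\theta)\varphi_m(\theta)|\le C(\theta g+Lg^{-2})+3\PP(|X_n-y|>L).
\]
\end{lemma}
\begin{proof}
Let $s=\max\{n-2g,0\}$ and $U=e^{i\theta X_s}$, so that $\E|U-e^{i\theta X_n}|\le2\theta g$. Apply Lemma~\ref{lem:sandwich} with
\[
f(x)=e^{i\theta x},\qquad A_j=\{jg\le X_s<(j+1)g\},\qquad y_j=(j-14)g,\qquad\ell=29g .
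\]
Here $j$ runs over those indices for which $[jg,(j+1)g)$ meets $[y-L-14g,y+L+14g]$. Then $\#\cJ\le CL/g$, and $\PP(G^c)\le\PP(|X_n-y|>L)+e^{-14g}$ by \eqref{eq:speed}. It remains to show that we may take $\delta=C/g$. This is trivial if $s=0$.

If $s>0$, move the space-time origin to $(jg,n-g)$. Outside an event of probability $Ce^{-g}$, the clock satisfies $T_{-R,R}\le14R$ for all integers $R\ge g$. Fix such a clock. The variables $\one_{A_j}$ and $U\one_{A_j}$ are sums over paths ending in $[0,g)$ at time $-g$, and each term depends on $\omega$ only along its path. The variable $V$ involves two walkers started within $15g$ of the origin at time $g$. All these paths lie in $\{|x|\le43|t|\}$, and they consult $\omega$ at $O(R^2)$ points with $|t|\le R$. The proof of Lemma~\ref{lem:flow}, with the Cone Bound in place of \eqref{eq:fcb}, now gives $\delta=C/g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
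Fix an integer $r$ with $r^{c/2}>8$, and put $k=r^2$.

\textbf{\underline{Claim.}} There is $S^*\ge2$ such that if $S_n\ge S^*$, then $S_{jn}\ge r^{1/4}S_n/8$ for some $1\le j\le k$.

Assume the claim, and note that $r^{1/4}>8$. By Lemma~\ref{lem:unbounded} there is $n_0$ with $S_{n_0}\ge S^*$. Iterating, we find $n_i\le r^{2i}n_0$ with $S_{n_i}\ge(r^{1/4}/8)^i$. If $\sigma=0$, then \eqref{eq:variance} and \eqref{eq:spread} give $S_{n_i}\le C(r^{1/4-c/2})^i$. This contradicts the choice of $r$.

To prove the claim, suppose that $S_n\ge S^*$ and that $S_{jn}<r^{1/4}S_n/8$ for all $j\le k$. Choose $\theta$ such that $\psi=\psi_n(\theta)$ satisfies $\psi\ge\theta^{1/4}S_n/2$. Then $\theta^{1/4}\le2\psi/S_n\le1$.

Let $K\ge2$, $g=\lceil\theta^{-3/4}\rceil$ and $L=K/\theta$. Then $L\ge g$ and $\theta g+Lg^{-2}\le2K\theta^{1/4}$. Apply Lemma~\ref{lem:char} at frequency $\theta/r$ to the pairs $(jn,n)$ for $1\le j<k$, choosing $y$ by \eqref{eq:trunc}. Summing the errors gives
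\[
|\varphi_{kn}(\theta/r)-\varphi_n(\theta/r)^k|\le Ck\bigl(K/S_n+r^{1/4}K^{-1/4}\bigr)\psi .
\]
By fixing first $K$ and then $S^*$, we make this at most $\psi/8$. By \eqref{eq:spread},
\[
|\varphi_n(\theta/r)|^{2k}\le(1-\psi/k)^k\le1-\psi/2 .
\]
Hence $\psi_{kn}(\theta/r)\ge\psi/4$. So $S_{kn}\ge(r/\theta)^{1/4}\psi/4\ge r^{1/4}S_n/8$, a contradiction.
\end{proof}

\section{Optimality}\label{sec:optimal}
Let $(\xi_t)_{t\in\Z}$ be a stationary sequence with values $\pm1$ and mean zero. Take $\rho=0$, $\cT=\Z$ and $\omega^+_{x,t}=\frac12+\frac14\xi_{\lfloor t\rfloor}$. This environment is elliptic, and
\begin{equation}\label{eq:decomp}
X_n-\E X_n=\tfrac14\Xi_n+\Theta_n,\qquad\Xi_n=\xi_1+\dots+\xi_n .
\end{equation}
Conditionally on $\xi$, the variable $\Theta_n$ is a sum of $n$ independent, bounded, centred variables of variance $\frac3{16}$. So it suffices to construct suitable sequences $\xi$.

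\begin{proof}[Proof of Theorem~\ref{thm:optimal}(a) and (b)]
Let $\gamma\ge1$. Take independent fair signs $\zeta_j$ and independent lengths $\ell_j$, $j\in\Z$, with $\PP(\ell_j\ge i)=i^{-\gamma-1}$ for $i\ge1$. Put
\[
j(t)=\min\{j\le t:j+\ell_j>t\},\qquad\xi_t=\zeta_{j(t)} .
\]
The sequence $(\xi_t)_{t\le0}$ is determined by the data with $j\le0$. Outside an event of probability $O(g^{-\gamma})$, the sequence $(\xi_t)_{t\ge g}$ agrees with a function of the data with $j\ge1$. So \eqref{eq:fcb} holds with $a=0$.

We have $\Xi_n=\sum_jN_j\zeta_j$, where $N_j=\#\{1\le t\le n:j(t)=j\}$. By the Paley--Zygmund inequality, conditionally on the lengths, $\Xi_n^2\ge\frac14\sum_jN_j^2$ with probability at least $\frac3{16}$.

Call $t$ \emph{free} if $j(t)=t$. This event is independent of $\ell_t$ and has probability $\prod_{i\ge2}(1-i^{-\gamma-1})\ge\frac12$. If $t\in[1,n]$ is free, then $N_t=\min\{\ell_t,n+1-t\}$.

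If $\gamma=1$, then $\E\ell_0^2=\infty$, so $n^{-1}\sum_jN_j^2\to\infty$ almost surely by the ergodic theorem. Hence $n^{-1/2}\Xi_n$ is not tight, and (a) follows from \eqref{eq:decomp}.

If $\gamma>1$, consider the events $\{t\text{ is free},\ \ell_t\ge n\}$ for $1\le t\le n/2$. They are disjoint, so $\PP(|\Xi_n|\ge n/4)\ge C^{-1}n^{-\gamma}$ for $n\ge2$. By Jensen's inequality, $|X_n-\E X_n|_q\ge\frac14|\Xi_n|_q\ge C^{-1}n^{1-\gamma/q}$. This proves (b).
\end{proof}

For the last part we impose constraints on the signs of block sums at a sparse sequence of scales. This device is borrowed from Bradley and Pruss \cite{BP}.

\begin{proof}[Proof of Theorem~\ref{thm:optimal}(c)]
Replacing $A$ by $2A+1$ to allow for rounding, it suffices to consider windows of integers. Fix an even integer $Q>4A+4$, and numbers $1=N_0<N_1<\cdots$ to be chosen below.

\textbf{Construction.}\quad Give the points of $\Z+\frac12$ i.i.d.\ heights $H\ge0$ with $\PP(H\ge k)=1/N_k$. A \emph{$k$-interval} is an interval between consecutive points of height at least $k$. For $k\ge1$, cut each $k$-interval $I$ into equal half-open pieces $I_1,\dots,I_Q$. Let $Z_i$ be the sum of $\xi_t$ over all $(k-1)$-intervals contained in $I_i$, and put
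\[
D_I=1+\prod_{i=1}^Q\sgn Z_i,\qquad\text{where }\sgn0=0 .
\]
Given the heights, let $\mu_0$ be the law of independent fair signs. Obtain $\mu_k$ from $\mu_{k-1}$ by multiplying the law on each $k$-interval $I$ by $D_I$, keeping distinct $k$-intervals independent.

Since $Q$ is even, $D_I$ is unchanged when all signs in $I$ are reversed. So $\mu_{k-1}$ is invariant under reversing any collection of $(k-1)$-intervals. Reversing those contained in $I_i$ changes the sign of $D_I-1$. Therefore $D_I$ has mean one, and it does not affect the $\mu_k$-law of $\xi$ on any set which misses $I_i$.

Say that a finite set $S\subset\Z$ \emph{sees} $I$ if it meets every piece of $I$. Remove the factors $D_I$ from the top level downwards, stopping at intervals that $S$ sees. We find that the law of $\xi|_S$ is unchanged if we keep only the factors of the seen intervals and their descendants. Almost surely, $S$ sees finitely many intervals. So the finite-dimensional laws of $\mu_k$ stabilise and define a limit $\mu$. Averaging $\mu$ over the heights gives a stationary sequence $\xi$ with mean zero.

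\textbf{Independence.}\quad Let $S$ be the union of two windows of length at most $Ag$, at distance at least $g$. Suppose that $S$ sees $I$, and let $\lambda$ be the length of the pieces of $I$. Each window meets at most $Ag/\lambda+2$ pieces. If $I$ met both windows, then the gap would contain no whole piece, so $g\le2\lambda$. This would give $Q\le4A+4$, which is false.

So a single window meets every piece of $I$. Then $(Q-2)\lambda\le Ag$, and $I$ lies within $\lambda<g/4$ of that window. Hence, given the heights, the two windows are independent, and the law of each depends only on the heights within $g/4$ of it. They are therefore independent unconditionally.

\textbf{A non-Gaussian limit.}\quad Let $W$ be a two-sided standard Brownian motion, and write $W(I)$ for its increment over $I$. Cut $\R$ into intervals $I$ by an independent unit rate Poisson process. Let $\nu$ be the law of $W([0,1])$ under the density
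\begin{equation}\label{eq:density}
\prod_{I\cap[0,1]\ne\emptyset}\Bigl(1+\prod_{i=1}^Q\sgn W(I_i)\Bigr).
\end{equation}
Expand \eqref{eq:density}, and write $W([0,1])=\sum_{I,i}W(I_i\cap[0,1])$. A term containing $\sgn W(I_i)$ has mean zero unless it also contains an increment from $I_i$. So the moments of $\nu$ of order less than $Q$ are those of a standard Gaussian. The moment of order $Q$ exceeds the Gaussian one by
\[
Q!\;\E\sum_I\prod_{i=1}^Q\sqrt{2/\pi}\;\frac{|I_i\cap[0,1]|}{|I_i|^{1/2}}>0 .
\]
Thus $\nu$ has a nonzero cumulant of order $Q$.

Suppose that $N_1,\dots,N_{k-1}$ have been fixed. Under $\mu_{k-1}$, averaged over the heights, the words on successive $(k-1)$-intervals form a stationary regenerative sequence. They are symmetric and have geometric lengths. The $\xi_t$ are uncorrelated, since two points see no interval. So Donsker's theorem holds for $\Xi$, with variance one.

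The endpoints of the $k$-intervals are an independent thinning of those of the $(k-1)$-intervals. As $N_k\to\infty$, after scaling time by $N_k$, they converge jointly with the partial sum process to a Poisson process independent of $W$. The product of the $D_I$ over the $k$-intervals meeting $[1,N_k]$ converges jointly to \eqref{eq:density}. It is uniformly integrable, since each factor is at most $2$ and the number of factors has bounded exponential moments.

Hence we can choose $N_k\ge kN_{k-1}$ so large that the averaged $\mu_k$-law of $N_k^{-1/2}\Xi_{N_k}$ is within $1/k$ of $\nu$ in the Prokhorov metric. The probability that $[1,N_k]$ sees an interval of level greater than $k$ is $O(N_k/N_{k+1})$, which tends to zero. So $N_k^{-1/2}\Xi_{N_k}$ converges in law to $\nu$ for the sequence $\xi$ as well.

By \eqref{eq:decomp}, $Y_{N_k}$ converges in law to the sum of $\frac14$ times a variable with law $\nu$ and an independent Gaussian. This limit has a nonzero cumulant of order $Q$, so it is not Gaussian.
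\end{proof}

\end{document}
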